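\documentclass[12pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ol}{\overline}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\uRep}{\underline{\mathrm{Rep}}}
\newcommand{\uPerm}{\underline{\mathrm{Perm}}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
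\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\phi}{\varphi}

\title{A characterization of the classical interpolation categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the semi-simple pre-Tannakian categories of characteristic~0 that have no proper non-trivial tensor subcategory and whose fundamental group has a non-trivial finite conjugacy class. Apart from super vector spaces, such a category is the representation category of a finite simple group, or an interpolation category of symmetric or projective classical groups. We also prove a general structure theorem: an oligomorphic group with a quasi-regular measure in characteristic~0 is smoothly approximable, unless it has a non-trivial quotient in which all c-smooth elements and all abelian normal subgroups are trivial. This answers a question of Harman and Snowden. A group whose c-smooth elements are dense need not be smoothly approximable, and it is so exactly when it has such a measure.
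\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Interpolating the symmetric groups, or a family of finite classical groups, produces pre-Tannakian categories \cite{Deligne, Knop, classical}. The oligomorphic construction of Harman and Snowden \cite{repst} produces these categories along with many others that have nothing to do with finite groups. In this paper we give an intrinsic condition that forces a category to be of the first kind. The result extends the classification of finite simple groups to pre-Tannakian categories.

\subsection{Simple tensor categories}

Let $\cT$ be a semi-simple pre-Tannakian category over an algebraically closed field of characteristic~0. A \defn{tensor subcategory} is a full subcategory that contains the unit and is closed under sums, summands, tensor products and duals. We say that $\cT$ is \defn{simple} if it has exactly two tensor subcategories.

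A \defn{finite symmetry} of $\cT$ is a pair $(A,\phi)$, where $A$ is an \'etale algebra in $\cT$ and $\phi$ is a tensor automorphism of the functor $X \mapsto A \otimes X$ from $\cT$ to $A$-modules. In other words, $\phi$ is an $A$-point of Deligne's fundamental group. If $\cT=\Rep(H)$, then a finite symmetry is an equivariant map from a finite $H$-set to $H$. Thus finite symmetries play the role of finite conjugacy classes. The transpositions give a non-trivial finite symmetry of Deligne's category $\uRep(\fS_t)$, and the transvections give one of $\uRep(\mathbf{Sp}_t)$.

\begin{problem} \label{prob:cat}
Classify the simple categories that have a non-trivial finite symmetry.
\end{problem}

For Tannakian categories, this asks for the list of finite simple groups.

\subsection{Smooth approximation}

Let $G$ be an oligomorphic group, always taken to be a closed permutation group on a countable set. An element of $G$ is \defn{c-smooth} if its centralizer is open. The characters of the categories $\uRep(G,\mu)$ are functions on the c-smooth elements \cite[\S 4]{classical}. These characters are the main tool with which Harman and Snowden identify their categories with ultraproduct categories.

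An open subgroup $U$ is \defn{homogeneous} if its normalizer has at most one orbit on $X^U$, for every transitive $G$-set $X$. The group $G$ is \defn{smoothly approximable} if it has a sequence of homogeneous subgroups, almost all of which have a fixed point on any given transitive $G$-set \cite[\S 5.2]{classical}. This is the condition under which $G$ is a limit of finite groups that can be interpolated. Harman and Snowden ask the following in \cite[\S 5.2]{classical}.

\begin{problem} \label{prob:grp}
If the c-smooth elements are dense in $G$, is $G$ smoothly approximable?
\end{problem}

\subsection{Results}

We solve both problems. By a \defn{projective classical group} we mean the quotient by its center of the general linear group (with the Levi topology), symplectic group, unitary group or orthogonal group of a space of countably infinite dimension over a finite field.

\begin{theorem} \label{thm:cat}
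Suppose that $\cT$ is simple and has a non-trivial finite symmetry. Then $\cT$ is equivalent to one of the following:
\begin{enumerate}[(a)]
\item the category of super vector spaces;
\item $\Rep(G)$, where $G$ is a finite simple group;
\item $\uRep(G,\mu)$, where $G$ is the infinite symmetric group or a projective classical group, and $\mu$ is a regular measure.
\end{enumerate}
\end{theorem}

The categories in (c) are $\uRep(\fS_t)$, the subcategories of the categories of \cite{classical} on which the scalars act trivially, and their analogs for orthogonal and unitary groups in characteristic~2 (Remark~\ref{rmk:list}). No assumption is made on the growth of $\cT$.

Our second theorem does not assume simplicity. Call a non-trivial topological group \defn{exotic} if it has no non-trivial c-smooth element and no non-trivial abelian normal subgroup. The group $\Aut(\bQ,<)$ behind the Delannoy category is an example.

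\begin{theorem} \label{thm:grp}
Let $G$ be an oligomorphic group with a quasi-regular measure in a field of characteristic~0. Then $G$ is smoothly approximable or has an exotic quotient.
\end{theorem}

When there is no exotic quotient, we also show that $G$ is built in finitely many steps from abelian groups and from powers of finite simple, symmetric and classical groups (Theorem~\ref{thm:layers}).

\begin{corollary} \label{cor:dense}
Suppose that the c-smooth elements are dense in the oligomorphic group $G$. Then $G$ is smoothly approximable if and only if it has a quasi-regular measure in a field of characteristic~0.
\end{corollary}

The measure cannot be omitted. In \S \ref{ss:example} we show that the answer to Problem~\ref{prob:grp}, as posed, is negative.

\begin{corollary} \label{cor:char}
Let $\mu$ be a regular measure in characteristic~0 on an oligomorphic group $G$ such that $\uRep(G,\mu)$ is semi-simple. If the characters of the simple objects are linearly independent, then $G$ is smoothly approximable.
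\end{corollary}

Harman and Snowden prove independence of characters for the general linear group. Corollary~\ref{cor:char} shows that it can only hold for limits of finite groups. The proofs of the theorems have four steps.

\textit{(a) Simple groups.} Let $S$ be an infinite simple normal subgroup consisting of c-smooth elements. Boundedly many conjugates of an element of $S$ generate a group of bounded order. It follows that $S$ is finitary linear, and so is alternating or classical by a theorem of Hall. This is the only step that uses the classification of finite simple groups.

\textit{(b) Topology.} The abstract group $S$ does not determine its closure in $G$. We show by a commutator argument that every open subgroup contains the elements of $S$ supported on some subspace of finite codimension, up to a correction in characteristic~2. The measure forces this subspace to be an orthogonal complement.

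\textit{(c) Layers.} A group with no exotic quotient preserves no order. This gives enough chain conditions to analyze its primitive actions, and leads to a finite normal series.

\textit{(d) Elements of prime order.} We lift an element of large prime order through the series, in such a way that it has few fixed points. A Frattini argument shows that the fixed points form a homogeneous substructure.

\subsection{Further comments}

\textit{(a) The dichotomy.} The two alternatives in Theorem~\ref{thm:grp} can both hold, as they do for the projective linear group with the parabolic topology. That group has the same tensor categories as its Levi version \cite[\S 7.1]{classical}, which has no exotic quotient.

\textit{(b) Connected groups.} Categories attached to connected groups, such as Deligne's interpolation of $\mathbf{PGL}_n(\mathbf{C})$, have infinitesimal symmetries in place of finite ones. Our methods say nothing about them.

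\subsection{Related work}

\begin{itemize}
\item Harman and Snowden \cite{discrete} show that a semi-simple category generated by an \'etale algebra comes from an oligomorphic group. This is how a group enters the proof of Theorem~\ref{thm:cat}.
\item Etingof and Snowden \cite{center} compute the Drinfeld centers of several oligomorphic categories. The c-smooth classes account for the center in the symmetric and classical cases, while the Delannoy and arboreal categories equal their centers. Theorem~\ref{thm:cat} is in the converse direction.
\item Kantor, Liebeck and Macpherson \cite{KLM} and Cherlin and Hrushovski \cite{CH} classify smoothly approximable structures. They start from finite approximations, which here must be produced. Our homogeneous substructures play the role of the envelopes of \cite{CH}. The special geometry in characteristic~2 also appears there.
\item Fischer's theorem on 3-transposition groups \cite{Fischer} is the model for recognizing classical groups from a conjugacy class.
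\item The method in \S \ref{ss:abstract} is Hall's \cite{Hall}. A related criterion for a group to be finitary is proved in \cite{BEST}. Leinen and Puglisi \cite{LP} describe the confined subgroups of finitary classical groups, which resemble the subgroups in \S \ref{ss:open}.
\end{itemize}

\subsection{Outline}

In \S \ref{s:tame} we prove some general facts about normal subgroups, and in \S \ref{s:classical} we collect what we need about classical groups. Steps (a) and (b) are carried out in \S \ref{s:simple}, step (c) in \S \ref{s:layers}, and step (d) in \S \ref{s:approx}. In \S \ref{s:app} we prove the remaining statements and give the counterexample.

\subsection{Notation}

\begin{description}[align=right,labelwidth=2.5cm,leftmargin=!]
\item[$\bF$] A finite field of characteristic $\ell$, with trace $\Tr \colon \bF \to \bF_\ell$
\item[$p$] A large prime
\item[$Z_G(A)$] The centralizer of $A$ in $G$
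\item[$G_{(A)}$] The pointwise stabilizer of $A$
\item[$I(V)$, $S(V)$] The isometry group and its simple finitary subgroup (\S \ref{ss:spaces})
\item[$\Sigma$, $\ol{S}$] A model group and its quotient by the center (\S \ref{ss:model})
\end{description}

\section{Normal subgroups} \label{s:tame}

\subsection{Set-up}

The topological groups we consider are Polish and pro-oligomorphic, and quotients are taken by closed normal subgroups. This class is stable under passing to open subgroups and quotients. We use two standard facts about Polish groups. A continuous surjective homomorphism between them is open, and a continuous homomorphism defined on a dense subgroup extends to the whole group.

All $G$-sets have open stabilizers, and a $G$-set is \defn{finitary} if it has finitely many orbits. Finitary sets are stable under products and under restriction to open subgroups \cite[\S 2.3]{repst}. In particular, an open subgroup has finitely many fixed points on a finitary set. A \defn{definable} set is a finitary set for some open subgroup, and a map is \defn{definable} if it is equivariant for some open subgroup.

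A measure $\mu$ assigns a value to each definable set. It is additive, invariant under definable bijections and conjugation, and multiplicative for maps whose fibers all have the same measure. It is \defn{regular} if it is non-zero on all transitive $G$-sets, and \defn{quasi-regular} if it is regular on an open subgroup. Regularity passes to open subgroups. See \cite[\S 2]{classical}. We say that $G$ is \defn{measured} if it has a quasi-regular measure in a field of characteristic~0. Open subgroups and quotients of measured groups are measured.

A normal subgroup is \defn{smooth} if its elements are c-smooth, and \defn{small} if it is smooth or abelian. It need not be closed.

\begin{lemma} \label{lem:lf}
Suppose $G$ acts faithfully on a finitary set $X$. Then $Z_G(U)$ is finite for each open subgroup $U$, and the c-smooth elements form a countable locally finite group. If $C$ is a c-smooth conjugacy class, then $n$ elements of $C$ generate a group whose order is bounded in terms of $C$ and $n$.
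\end{lemma}

\begin{proof}
The graph of an element of $Z_G(U)$ is one of the finitely many $U$-stable subsets of $X^2$. Finitely many c-smooth elements lie in some $Z_G(U)$, with $U$ taken from a countable basis. Finally, $G$ has finitely many orbits on $C^n$.
\end{proof}

\begin{lemma} \label{lem:cover}
Let $N$ be a normal subgroup that is the union of conjugation stable subsets $D_1 \subset D_2 \subset \cdots$, and let $U$ be an open subgroup. Then $N=D_k \cdot (N \cap U)$ for some $k$.
\end{lemma}

\begin{proof}
The sets $\{(x,dx) \mid d \in D_k\}$ form an ascending chain of $G$-stable subsets of $(G/U)^2$, which must stabilize.
\end{proof}

\begin{lemma} \label{lem:torsion}
An element $a$ of a small normal subgroup $A$ has finite orbits on every $G$-set.
\end{lemma}

\begin{proof}
It suffices to find an open subgroup fixing all the points $a^ix$. If $A$ is smooth, take $Z_G(a) \cap G_x$. If $A$ is abelian, take $G_x \cap G_{ax}$. Indeed, for $u$ in this group, $uau^{-1}$ and $a$ agree at $x$, and thus on $Ax$.
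\end{proof}

\subsection{Tame groups}

We say that $G$ is \defn{tame} if it has no exotic quotient. This means that every non-trivial quotient has a non-trivial small normal subgroup.

\begin{proposition} \label{prop:tame}
Suppose $G$ is tame.
\begin{enumerate}[(a)]
\item Every open subgroup of $G$ is tame.
\item Every non-trivial normal subgroup $N$ contains a non-trivial small normal subgroup of $G$.
\item Every $G$-invariant preorder on a non-empty finitary $G$-set $X$ has a minimal element.
\end{enumerate}
\end{proposition}

\begin{proof}
Define closed normal subgroups $N_\alpha$, indexed by ordinals, as follows. Put $N_0=1$. If $N_\alpha \ne G$, choose a non-trivial small normal subgroup $A_\alpha/N_\alpha$ of $G/N_\alpha$, and let $N_{\alpha+1}$ be the closure of $A_\alpha$. At limit ordinals take the closure of the union. The series reaches $G$.

(a) Let $L$ be a proper closed normal subgroup of an open subgroup $U$. Take $\alpha$ minimal with $N_\alpha \cap U \not\subset L$. Since $U$ is open and $L$ is closed, we have $\alpha=\beta+1$ and $A_\beta \cap U \not\subset L$. The image of $A_\beta \cap U$ in $U/L$ is small.

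(b) Take $\alpha$ minimal with $N \cap N_\alpha \ne 1$. If $\alpha=\beta+1$ and $N \cap A_\beta \ne 1$, then this group embeds equivariantly in $A_\beta/N_\beta$, and so is small. In all other cases $N$ meets a dense $G$-stable subgroup of $N_\alpha$ trivially. It therefore centralizes $N_\alpha$, and $N \cap N_\alpha$ is abelian.

(c) We show by induction on $\alpha$ that $x \le gx$ implies $gx \le x$ for $g \in N_\alpha$. A subgroup has the same orbits as its closure, so it is enough to pass from $N_\beta$ to $A_\beta$. Let $g \in A_\beta$. By Lemma~\ref{lem:torsion}, applied to $X/N_\beta$, we have $g^rx \in N_\beta x$ for some $r \ge 1$. Thus $x \le gx \le \cdots \le g^rx \le x$. It follows that a strictly descending chain meets each $G$-orbit at most once.
\end{proof}

We say that a smooth normal subgroup $M$ of $G$ is a \defn{simple sum} if $M=\bigoplus_{y \in Y} S_y$ is a restricted direct product of non-abelian simple groups that are permuted transitively by $G$. Then $Y$ is a transitive $G$-set.

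\begin{proposition} \label{prop:socle}
Suppose $G$ is tame. Let $N$ be a non-trivial normal subgroup that contains no non-trivial abelian normal subgroup of $G$. Then $N$ contains a simple sum.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:tame}(b), $N$ contains a non-trivial c-smooth class $C$. The group $M=\langle C \rangle$ has trivial center. Taking commutators with elements of $C$, we see that every non-trivial normal subgroup of $M$ meets the finitary set $D=C^{-1}C \setminus \{1\}$. Thus one of the finitely many classes in $D$ generates a minimal normal subgroup of $G$. Replacing $C$ by this class, we may assume that $M$ is minimal.

Order $D$ by inclusion of normal closures in $M$. A minimal element exists by Proposition~\ref{prop:tame}(c), and its normal closure $S$ is a minimal normal subgroup of $M$. The $G$-conjugates of $S$ commute with each other and generate $M$. Hence $S$ is non-abelian and simple, and $M$ is the restricted direct product of these conjugates.
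\end{proof}

\section{Classical groups} \label{s:classical}

\subsection{Set-up} \label{ss:spaces}

A \defn{classical space} is an $\bF$-vector space $V$ of countably infinite dimension with a non-degenerate form $\langle,\rangle$ of one of four types. In \defn{symplectic} type the form is alternating. In \defn{unitary} type it is hermitian. In \defn{orthogonal} type it is the polarization of a given quadratic form. In \defn{linear} type we have $V=V_0 \oplus V_1$, and the form is symmetric and vanishes on $V_0$ and on $V_1$. In this last type subspaces and isometries are graded, and vectors are homogeneous unless we regard $V$ as an additive group.

The form is linear in the first variable, and $\langle y,x \rangle=\epsilon \ol{\langle x,y \rangle}$ with $\epsilon=\pm 1$. The \defn{norm} of $x$ is the value of the quadratic form in orthogonal type, and is $\langle x,x \rangle$ otherwise. A non-zero vector of norm zero is \defn{singular}.

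Let $I(V)$ be the isometry group of $V$. The \defn{rank} of $s \in I(V)$ is the dimension of $(s-1)V$. Let $S(V)$ be the union of the derived groups of the $I(E)$, where $E$ runs over the finite non-degenerate subspaces. This is an infinite simple group. The following facts reduce to finite dimensions, for which see \cite{Taylor}.
\begin{itemize}
\item The space $V$ is an orthogonal sum of hyperbolic planes. Every finite space with a (possibly degenerate) form of the same type embeds in it.
\item (Witt's theorem.) An isometry between subspaces of a finite non-degenerate space extends to that space. An isometry between finite subspaces of $V$ extends to an element of $S(V)$. In particular, $S(V)$ is dense in $I(V)$.
\item For $v$ singular, let $Q_v \subset S(V)$ be the group of isometries that fix $v$ and act trivially on $v^\perp/\bF v$. An element of $Q_v$ acts on $v^\perp$ by $z \mapsto z+\langle z,w \rangle v$, where the \defn{parameter} $w \in v^\perp$ is defined modulo $v$. Let $V_v$ be $V$, or in linear type the graded piece not containing $v$. We take $w$ in $v^\perp \cap V_v$, and all such $w$ occur. The parameter is additive, and its kernel $Z_v$ is finite. It is trivial in linear and orthogonal type.
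\item If $v$ and $v'$ are singular and $\langle v,v' \rangle=1$, then $v'$ has trivial stabilizer in $Q_v$, and $Q_v$ and $Q_{v'}$ generate $S(V)$.
\end{itemize}

The next lemma is the analog of the fact that two permutations whose supports meet in one point have a 3-cycle as commutator.

\begin{lemma} \label{lem:comm}
Let $a=1+\alpha$ and $b=1+\beta$ be isometries, and let $x$ and $y$ be vectors such that $v=\alpha x$ and $w=\beta y$ are non-zero. Suppose that $\langle v,x \rangle=\langle w,y \rangle=0$, and that
\[
\langle i,j \rangle=\langle i,x \rangle \langle y,j \rangle \qquad (i \in \alpha V,\ j \in \beta V).
\]
Then $v$ is singular, and $aba^{-1}b^{-1}$ lies in $Q_v$ and has parameter $-\epsilon w$.
\end{lemma}

\begin{proof}
Since $x$ and $x+v$ have the same norm, $v$ is singular. The same holds for $w$. The kernel of $\beta$ is $(\beta V)^\perp$, and similarly for $\alpha$. The hypothesis therefore gives $\beta i=\langle i,x \rangle w$ and $\alpha j=\epsilon \langle j,y \rangle v$. It also shows that $bv=v$ and that $w$ is orthogonal to $\alpha V$, and so to $b\alpha V$. For any $z$ we have $\langle \alpha z,x \rangle=-\langle az,v \rangle$ and $\langle \beta z,y \rangle=-\langle bz,w \rangle$. Hence
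\[
(ab-ba)z=-\epsilon\langle bz,w \rangle v+\langle az,v \rangle w=-\epsilon\langle baz,w \rangle v+\langle baz,v \rangle w.
\]
Thus the commutator is $z \mapsto z-\epsilon\langle z,w \rangle v+\langle z,v \rangle w$.
\end{proof}

\subsection{Open subgroups}

Versions of the following lemma appear in \cite[\S 6.5]{classical} and \cite{CH}. We give a proof that covers all types. The same statement holds for $\Sym(\Omega)$, with finite subsets in place of subspaces \cite[Proposition~14.1]{repst}.

\begin{lemma} \label{lem:wei}
Let $H$ be an open subgroup of $I=I(V)$, and let $A$ be the finite subspace of vectors with finite $H$-orbit. Then $H$ contains $I_{(A)}$.
\end{lemma}

\begin{proof}
Choose a finite subspace $A$ of minimal dimension with $I_{(A)} \subset H$. It suffices to show that $H$ preserves $A$. Suppose that $B=hA$ differs from $A$ for some $h \in H$. Write $A=A_0 \oplus \bF a$ with $A \cap B \subset A_0$. Then $a \notin A_0+B$.

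Let $O$ and $O'$ be the orbits of $a$ under $I_{(A_0)}$ and $H \cap I_{(A_0)}$, and let $a' \in O \setminus A$. Choose $w \in (A_0+B)^\perp$, not in $A+B$, with the same norm as $a'-a$ and the same pairing with $a$. By Witt's theorem, $a+w$ is conjugate to $a$ under $I_{(A_0+B)}$ and to $a'$ under $I_{(A)}$. Both groups lie in $H \cap I_{(A_0)}$, and so $a' \in O'$. Thus $O'$ is a cofinite block of imprimitivity in the infinite set $O$, and so equals $O$. It follows that $H$ contains $I_{(A_0)}$, a contradiction.
\end{proof}

\subsection{Model groups} \label{ss:model}

A \defn{model group} $\Sigma$, with its dense simple normal subgroup $S$, is one of the following.
\begin{enumerate}[(i)]
\item $\Sigma=\Sym(\Omega)$ and $S=\Alt(\Omega)$, with $\Omega$ countably infinite.
\item $\Sigma=I(V)$ and $S=S(V)$, with $V$ a classical space.
\item Let $\ell=2$, let $V$ be of orthogonal type, and let $V^+$ be the sum of $V$ and a hyperbolic plane with standard basis $e,f$. Then $\Sigma$ and $S$ are the stabilizers of $u=e+f$ in $I(V^+)$ and $S(V^+)$.
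\end{enumerate}
In case (iii), the action on $u^\perp/\bF u=V$ identifies $S$ with the finitary symplectic group of $V$, but the topology differs from the one in (ii). In all cases the centralizer of $S$ in $\Sigma$ is the center of $\Sigma$, which is finite. We write $\ol{S}$ for the quotient of $\Sigma$ by its center.

For $n \ge 1$ and a prime $p \ne \ell$ we define a \defn{test element} $\sigma_{n,p} \in \Sigma$ of order $p$, up to conjugacy. In case (i) it is a product of disjoint $p$-cycles with exactly $n$ fixed points. In case (ii), write $V$ as the orthogonal sum of $n$ hyperbolic planes and infinitely many hyperbolic spaces $W \oplus W^*$, where $W$ is the reduced regular representation of $\bZ/p$. Then $\sigma_{n,p}$ is a generator of $\bZ/p$, acting trivially on the $n$ planes. In case (iii) we use the test element of $I(V) \subset \Sigma$.

\begin{lemma} \label{lem:fixed}
Let $\Sigma=\Sigma_1 \times \cdots \times \Sigma_r$ be a product of model groups, let $\sigma \in \Sigma$ have components $\sigma_{n,p}$, and let $X$ be a transitive $\Sigma$-set. Suppose $p$ is large in terms of $X$. Then $\#X^\sigma$ is bounded in terms of $X$ and $n$, and $Z_\Sigma(\sigma)$ has at most one orbit on $X^\sigma$. Moreover, $X^\sigma$ is non-empty if $n$ is large in terms of $X$.
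\end{lemma}

\begin{proof}
For $x \in X$, let $A_i(x)$ be the finite set attached by Lemma~\ref{lem:wei} to the stabilizer of $x$ in $\Sigma_i$. (In case (iii) it is a subspace of $V^+$ containing $u$.) Let $E_i$ be the fixed set of the $i$th component of $\sigma$. Take $p>\#A_i(x)$ for all $i$. If $\sigma$ fixes $x$ then it preserves $A_i(x)$, and so $A_i(x) \subset E_i$. Conversely, if these inclusions hold then $x$ is fixed by the pointwise stabilizer of the $E_i$. This open subgroup contains $\sigma$ and does not depend on $p$, which gives the bound. For large $n$ we can move each $A_i(x)$ into $E_i$, and so $X^\sigma$ is non-empty.

Suppose $x$ and $sx$ are both fixed. By Witt's theorem in $E_i$, some element of $\Sigma$ supported on the $E_i$ agrees with $s$ on the $A_i(x)$. It commutes with $\sigma$ and maps $x$ to $sx$.
\end{proof}

\section{Simple normal subgroups} \label{s:simple}

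\subsection{Statement}

This section is devoted to the following theorem.

\begin{theorem} \label{thm:simple}
Let $S$ be an infinite simple smooth normal subgroup of a measured group $G$. Then $S$ can be identified with the simple subgroup of a model group $\Sigma$ so that the following hold.
\begin{enumerate}[(a)]
\item The inclusion $S \to G$ extends to a continuous homomorphism $\Sigma \to G$.
\item This identifies $\ol{S}$ with an open normal subgroup of finite index in $G/Z_G(S)$.
\item The group $G$ preserves the conjugacy class of each $\sigma_{n,p}$ in $\ol{S}$.
\end{enumerate}
\end{theorem}

\subsection{The abstract group} \label{ss:abstract}

A linear map $s$ is \defn{finitary} if $s-1$ has finite rank. Besides the classification of finite simple groups, we use the following results.
\begin{itemize}
\item A countably infinite simple locally finite group is an ascending union of finite subgroups $H_i$, with maximal normal subgroups $M_i$, such that $H_i \cap M_{i+1}=1$ \cite[Ch.~4]{KW}.
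\item A finite simple group of Lie type is generated by a number of conjugates of any non-trivial element that is bounded in terms of the rank \cite{GS}.
\item An infinite simple locally finite group with a faithful finitary representation is alternating, or a finitary special linear, symplectic, unitary or orthogonal group of an infinite dimensional space over a locally finite field, or linear in finite dimension \cite[Theorem~1.1]{Hall}. In the last case it is of Lie type over a locally finite field \cite{HaS, Thomas}.
\end{itemize}

\begin{proposition} \label{prop:abstract}
The group $S$ is isomorphic to $\Alt(\Omega)$ with $\Omega$ countable, or to $S(V)$ for a classical space $V$.
\end{proposition}

\begin{proof}
Fix $c \ne 1$ in $S$. The group $G/Z_G(S)$ contains $S$ and acts faithfully on the class of $c$. By Lemma~\ref{lem:lf}, $S$ is countable and locally finite, and $n$ conjugates of $c$ generate a group of order at most some $f(n)$. The same bound holds for the image of $c$ in the simple groups $T_i=H_i/M_i$, whose orders tend to infinity. By \cite{GS}, only finitely many $T_i$ have a given Lie rank. We may thus assume that the $T_i$ are all alternating, or all classical with natural modules $N_i$ of dimension tending to infinity. We regard the natural module of a special linear group as carrying the zero form.

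We claim that $c$ moves boundedly many points in the first case, and differs from a scalar by a map of bounded rank in the second. Suppose not, and fix $m>f(2)$. For suitable $i$ there are $u_1,\ldots,u_m$ such that the $u_j$ and $cu_j$ are distinct points, respectively form a basis of a totally singular subspace. This is clear in the first case. In the second, suppose the vectors chosen so far and their images under $c$ span $W$. The space $N'=W^\perp \cap c^{-1}W^\perp$ has bounded codimension. Given $W'$ of bounded dimension, there is $y \in N'$ such that $y$ and $cy$ are independent modulo $W'$. Otherwise $c$ would agree with a scalar modulo $W'$ on a subspace of bounded codimension. We can thus find $y_1,\ldots,y_5 \in N'$ such that the $y_j$ and $cy_j$ are independent modulo $W$. By the Chevalley--Warning theorem, the span of the $y_j$ contains a singular vector $u$ with $\langle u,cu \rangle=0$. This is the next vector.

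Choose $t \in T_i$ with $tu_j=cu_j$ and $tcu_j=u_{j+1}$, with indices modulo $m$. Then $tct^{-1}c$ maps $u_j$ to $u_{j+1}$, and so has order at least $m$ in $T_i$. This contradiction proves the claim.

Every $s \in S$ is a product of conjugates of $c^{\pm 1}$. Thus for large $i$ its image has a lift to $\mathbf{GL}(N_i)$ that differs from the identity by bounded rank, and this lift is unique. (In the alternating case let $N_i$ be the permutation module.) These lifts give a faithful finitary representation of $S$ on an ultraproduct of the $N_i$, and so Hall's theorem applies. If $S$ were linear in finite dimension, or classical over an infinite field, then $c$ would be a non-central element of finite quasi-simple subgroups of fixed Lie rank and unbounded order. This contradicts \cite{GS}.
\end{proof}

\subsection{The action on the space}

\begin{lemma} \label{lem:action}
Suppose $S=S(V)$. There is an open subgroup $G_1$ of $G$, and a finite non-degenerate subspace with orthogonal complement $V'$, such that $S(V')$ is a normal subgroup of $G_1$. The action of $S(V')$ on $V'$ extends to a smooth action of $G_1$ by isometries, whose kernel centralizes $S$.
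\end{lemma}

\begin{proof}
Let $Z$ and $Z^-$ be opposite long root subgroups of $S$, and let $V'$ be their common fixed space. Let $R$ be the largest normal $\ell$-subgroup of $Z_S(Z)$, which is the unipotent radical of the normalizer of $Z$. As an $S(V')$-module, $R/Z$ is $V' \oplus V'$ in orthogonal type and $V'$ otherwise. Moreover, $R$ and $Z^-$ generate $S$.

The open subgroup $G_0=Z_G(Z \cup Z^-)$ normalizes $R$. It also normalizes $S(V')$, which is the smallest subgroup of finite index in $S \cap G_0$. Thus $G_0$ acts smoothly on $R/Z$, and acts on the finite ring of $S(V')$-endomorphisms of this group. The kernel of the latter action acts $\bF$-linearly on $V'$. As it normalizes $S(V')$, it preserves the form up to scalars. Let $G_1$ be the subgroup that preserves the form.

Suppose $g \in G_1$ acts trivially on $V'$. Then $g$ centralizes $S(V')$, and $r \mapsto grg^{-1}r^{-1}$ is an $S(V')$-invariant homomorphism $R/Z \to Z$, which must be trivial. Thus $g$ centralizes $R$ and $Z^-$, and so $S$.
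\end{proof}

\subsection{Open subgroups} \label{ss:open}

In \S \ref{ss:open} only, $G$ is any measured group that acts smoothly by isometries on a classical space $V$, and has $S=S(V)$, with its usual action, as a normal subgroup.

Let $U$ be an open subgroup and put $H=S \cap U$. By Lemma~\ref{lem:cover}, there is $k$ such that
\begin{equation} \label{eq:dense}
\text{every $s \in S$ has the form $dh$, where $h \in H$ and $d$ has rank $\le k$.}
\end{equation}
We call a singular vector $v$ \defn{good} if $H \cap Q_v$ has finite index in $Q_v$. The group $U$ permutes the good vectors.

\begin{lemma} \label{lem:good}
There are good vectors $v$ and $v'$ with $\langle v,v' \rangle=1$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We show that $v$ is good if $H \cap Q_v$ is infinite. Let $Y \subset V_v$ be the additive group of parameters of elements of $H \cap Q_v$. It is stable under $S \cap U_v$. Applying \eqref{eq:dense} to $U_v$, we see that each $sY$, with $s \in S$, equals $dY$ with $d$ of bounded rank. Thus the indices $[Y:Y \cap sY]$ are bounded. A subgroup that meets its conjugates with bounded index is commensurable with a normal subgroup \cite{Schlichting, BL}. Applying this in $V_v \rtimes S$, we find that $Y$ is commensurable with an $S$-stable subgroup of $V_v$. The only such subgroups are $0$ and $V_v$, so $Y$ is finite or of finite index.

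\textit{Step 2.} The vectors with finite $U$-orbit lie in a finite non-degenerate subspace $E$. By \eqref{eq:dense} for $U_{(E)}$, there is $a=1+\alpha$ in $H$ of rank at least~3 that fixes $E$ pointwise. The space $J=\alpha V$ lies in $E^\perp$, and so its non-zero elements have infinite $U$-orbits. A finite set of points with infinite orbits can be moved off any finite set, by Neumann's lemma \cite[\S 3.3]{DM}. Hence there are $u_1,u_2,\ldots \in U$ such that the spaces $u_iJ$ are linearly independent.

By Chevalley--Warning there is $x$ such that $v=\alpha x$ is non-zero and $\langle v,x \rangle=0$. In linear type any homogeneous $x$ with $\alpha x \ne 0$ will do, and we choose another such vector $y$ of the opposite degree. In the other types put $y=x$. Let $w=\alpha y$.

Let $L=u_1J \oplus \cdots \oplus u_nJ$, and let $\pi$ be any sesquilinear form on $L$ (pairing opposite degrees, in linear type). Use $\pi$ to define the pairing between the two summands of $L \oplus L$, and embed this space in $V$. Witt's theorem then gives $s \in S$ with $\langle l,sl' \rangle=\pi(l,l')$ for $l,l' \in L$. By \eqref{eq:dense}, there is $h \in H$ such that
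\begin{equation} \label{eq:error}
\langle l,hl' \rangle=\pi(l,l')+\eta(l,l'),
\end{equation}
where $\eta$ is a form of rank at most $k$.

\textit{Step 3.} Say that $(i,j)$ is a \defn{hit} for a form $\pi'$ on $L$ if $\pi'(u_iz,u_jz')=\langle z,x \rangle\langle y,z' \rangle$ for all $z,z' \in J$. Fix $\eta$ and choose $\pi$ uniformly at random. The $n^2$ pairs are hits for $\pi+\eta$ independently, with a probability $\delta>0$ that does not depend on $n$. The probability of fewer than $\delta n^2/2$ hits is at most $\exp(-\delta n^2/8)$, and there are only $\exp(O(n))$ forms of rank at most $k$. For large $n$ we can therefore choose $\pi$ so that $\pi+\eta$ has at least $\delta n^2/2$ hits for every such $\eta$.

Take $h$ as in \eqref{eq:error}. Some $i$ occurs in at least $\delta n/2$ hits $(i,j)$. For each of them, apply Lemma~\ref{lem:comm} to the conjugates of $a$ by $u_i$ and $hu_j$. We obtain elements of $H \cap Q_{u_iv}$ with parameters $-\epsilon hu_jw$, and these vectors are linearly independent. Since $H \cap Q_{u_iv}$ is conjugate to $H \cap Q_v$ and $n$ is arbitrary, $H \cap Q_v$ is infinite. Thus $v$ is good, and by symmetry so is $w$.

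Finally, take $n>k$ and choose $\pi$ so that the matrix $\pi(u_iv,u_jw)$ is invertible. By \eqref{eq:error}, the good vectors $u_iv$ and $hu_jw$ are not orthogonal for some $i$ and $j$. Rescaling one of them completes the proof.
\end{proof}

The next lemma is where the measure enters. Its proof is a counting version of the Fourier argument in \cite[\S 3.6]{classical}.

\begin{lemma} \label{lem:dual}
We have $\mu(V) \ne 0$. Every definable additive map $\lambda \colon V \to \bF_\ell$ has the form $\Tr\langle -,z \rangle$ for some $z \in V$.
\end{lemma}

\begin{proof}
Choose $U$ on which $\mu$ is regular, and take $v$ and $v'$ as in Lemma~\ref{lem:good}. The orbit of $v'$ under the open subgroup $(H \cap Q_v)(U_v \cap U_{v'})$ has non-zero measure, and is in definable bijection with $H \cap Q_v$. The measures of $H \cap Q_v$, $Q_v$ and $V_v$ differ by non-zero rational factors. Thus $\mu(V_v) \ne 0$. The same holds for $v'$, and so $\mu(V) \ne 0$ in all types.

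Identify $V$ with the group of maps $\Tr\langle -,z \rangle$, and put $W=V+\bF_\ell\lambda$. Compute the measure of $\{(z,\lambda') \in V \times W \mid \lambda'(z)=1\}$ by projecting to each factor. The non-empty fibers are cosets of subgroups of index $\ell$, and so
\[
(\mu(V)-1)\,\mu(W)=(\mu(W)-1)\,\mu(V).
\]
Thus $\mu(W)=\mu(V)$. Since $\mu(W)=[W:V]\,\mu(V)$, we have $W=V$.
\end{proof}

It follows that a definable additive map from $V$ to a finite group vanishes on $E^\perp$, for some finite non-degenerate $E$. We say that we are in the \defn{quadratic case} if $V$ is symplectic, $\ell=2$, and the form is the polarization of a definable quadratic form $q$. Two such quadratic forms differ by an additive map, and so agree on some $E^\perp$.

\begin{proposition} \label{prop:open}
Every open subgroup $U$ contains $S(E^\perp)$ for some finite non-degenerate $E$. In the quadratic case, $E^\perp$ is regarded here as an orthogonal space via $q$.
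\end{proposition}

\begin{proof}
Take $v$ and $v'$ as in Lemma~\ref{lem:good}, and let $P$ be their span. The parameters of $H \cap Q_v$ form a definable subgroup of finite index in $V_v$. They therefore include $E^\perp \cap V_v$ for some $E \supset P$, and we may assume the same for $v'$. Put $V''=P \oplus E^\perp$. If $H$ contains $Z_v$ and $Z_{v'}$, then it contains the groups $Q_v$ and $Q_{v'}$ of the space $V''$, and so contains $S(V'')$. This applies in linear and orthogonal type. It also applies in unitary type, and in symplectic type with $\ell$ odd, since then $Z_v$ consists of commutators of elements with parameters in $E^\perp$.

Suppose now that $V$ is symplectic and $\ell=2$. Write $(w,z)$ for the element of $Q_v$ that maps $v'$ to $v'+w+zv$, where $w \in P^\perp$ and $z \in \bF$. Then
\[
(w,z)(w',z')=(w+w',\,z+z'+\langle w,w' \rangle).
\]
Let $Z_0=\{z \mid (0,z) \in H\}$. For $w \in E^\perp$ there is a unique $z(w) \in \bF/Z_0$ with $(w,z(w)) \in H$. Suppose $c \in \bF^\times$ satisfies $\Tr(cZ_0)=0$. The map $t \mapsto \Tr(c\,z(tw))$ is additive, and so equals $\Tr(ct^2q_c(w))$ for a unique $q_c(w) \in \bF$. The group law shows that $q_c$ is a definable quadratic form on $E^\perp$ with polarization $\langle,\rangle$, and it extends to such a form on $V$.

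Outside the quadratic case there is thus no such $c$. Then $H$ contains $Z_v$, and likewise $Z_{v'}$, and we are done. In the quadratic case, enlarge $E$ so that all the $q_c$ agree with $q$ on $E^\perp$. Then $(w,q(w)) \in H$ for all $w \in E^\perp$. These elements form the group $Q_v$ of the orthogonal space $V''$ in which $v$ and $v'$ are singular and $E^\perp$ carries $q$. The same applies to $v'$, and the result follows.
\end{proof}

\subsection{Proof of the theorem}

We return to the setting of Theorem~\ref{thm:simple}.

\textit{The alternating case.} Suppose $S=\Alt(\Omega)$. Then $\Aut(S)=\Sym(\Omega)$ \cite[\S 8.2]{DM}, so $G$ acts on $\Omega$ with kernel $Z_G(S)$. The action is smooth, since a point is the intersection of the supports of two 3-cycles. Let $U$ be open and put $H=S \cap U$. By Lemma~\ref{lem:cover}, there is $k$ such that every element of $S$ agrees with an element of $H$ outside $k$ points.

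As in Lemma~\ref{lem:good}, there is $a \ne 1$ in $H$ whose support $J$ has pairwise disjoint translates $u_iJ$ with $u_i \in U$. Choose $s \in S$ such that $su_{2i}J$ meets $u_{2i-1}J$ in one point for all $i \le n$, and approximate it by $h \in H$. For at least $n-k$ values of $i$, the commutator of the conjugates of $a$ by $u_{2i-1}$ and $hu_{2i}$ is a 3-cycle that moves two points of $u_{2i-1}J$. Thus the $H$-invariant equivalence relation generated by the supports of the 3-cycles in $H$ has arbitrarily many disjoint related pairs. It cannot also have $k+1$ disjoint unrelated pairs, as some element of $S$ would map $k+1$ disjoint related pairs to them. So one class is cofinite, and $H$ contains its alternating group. Hence $S \to G$ is continuous, and extends to a section of $G \to \Sym(\Omega)$. This proves (a), (b) and (c).

\textit{The classical case.} Suppose $S=S(V)$, and apply Proposition~\ref{prop:open} to the pair $(G_1,V')$ of Lemma~\ref{lem:action}. In the quadratic case extend $q$ to $V$ and take the model (iii). Otherwise take the model (ii).

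(a) The groups $S(E^\perp)$ form a neighborhood basis of the identity for the topology that $\Sigma$ induces on $S$. Thus $S \to G$ is continuous, and extends to $\Sigma$.

(b) In the quadratic case, replace $G_1$ by its stabilizer of $q$ and regard $V'$ as an orthogonal space. By continuity, the subgroup $I(V')$ of $\Sigma$ maps to $G_1$ and splits the action map $G_1 \to I(V')$. The kernel of this action centralizes $S$. Hence the image of $\Sigma$ in $G/Z_G(S)$ contains that of $G_1$, and is open. It is then the closure of $S$, so it is normal, and an open normal subgroup has finite index. The kernel of $\Sigma \to G/Z_G(S)$ is the centralizer of $S$ in $\Sigma$, which proves (b).

(c) Put $\tilde{V}=V$ for the model (ii) and $\tilde{V}=V^+/\bF u$ for the model (iii). By Lemma~\ref{lem:wei}, the commensurability classes of open subgroups of $\ol{S}$ correspond to the finite subspaces of $\tilde{V}$, with the order reversed. Thus $g \in G$ acts on the lattice of these subspaces. By the fundamental theorem of projective geometry, it acts through a semilinear bijection $\phi$ (in linear type, one on each graded piece, possibly exchanging them). For $s \in \ol{S}$, the maps $gsg^{-1}$ and $\phi s\phi^{-1}$ agree up to scalars. For $s \in S$ both are finitary, and so they are equal. Hence $\phi$ normalizes $S$.

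For the model (ii), it follows that $\phi$ preserves the form up to a scalar and a field automorphism. The representation $W$ is self-dual and defined over $\bF_\ell$, so $\phi\sigma_{n,p}\phi^{-1}$ again fits the description of $\sigma_{n,p}$.

For the model (iii), $\phi$ preserves the hyperplane $V$ of $\tilde{V}$. The lines outside $V$ are spanned by the vectors $e+w$ with $w \in V$. By Witt's theorem they form two $S$-orbits, distinguished by $\Tr q(w)$. The difference of the measures of these orbits is $\gamma=\int_V (-1)^{\Tr q(w)}\,dw$, and
\[
\gamma^2=\int_V (-1)^{\Tr q(z)} \int_V (-1)^{\Tr\langle w,z \rangle}\,dw\,dz=\mu(V).
\]
This is non-zero by Lemma~\ref{lem:dual}, so $g$ does not exchange the orbits. After multiplying $g$ by an element of $S$, we may assume that $\phi$ fixes the line spanned by $e$. Then $\phi$ normalizes the stabilizer of this line in $S$, whose only invariant quadratic forms on $V$ are the multiples of $q$. Thus $\phi|_V$ preserves $q$ up to a scalar and a field automorphism, and we conclude as before. \qed

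\section{The structure of tame groups} \label{s:layers}

\subsection{Layers}

Let $G$ be measured, and let $M=\bigoplus_{y \in Y} S_y$ be a simple sum in $G$. If the $S_y$ are infinite, then Theorem~\ref{thm:simple}, applied to $G_y$, gives groups $\Sigma_y$ and $\ol{S}_y$. If they are finite, put $\Sigma_y=\ol{S}_y=S_y$. A closed normal subgroup $N$ of $G$ is a \defn{layer} if it is abelian of finite exponent, or if it contains a simple sum and conjugation gives a topological isomorphism $N \to \prod_{y \in Y} \ol{S}_y$.

\begin{theorem} \label{thm:layers}
A tame measured oligomorphic group $G$ has closed normal subgroups $1=N_0 \subset \cdots \subset N_r=G$ such that each $N_{i+1}/N_i$ is a layer of $G/N_i$.
\end{theorem}

We need three lemmas.

\begin{lemma} \label{lem:sum}
Let $M=\bigoplus_{y \in Y} S_y$ be a simple sum in a measured group. Then every open subgroup $U$ contains all but finitely many of the $S_y$.
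\end{lemma}

\begin{proof}
Put $H=M \cap U$. By Lemma~\ref{lem:cover}, there is $k$ such that every element of $M$ agrees with an element of $H$ outside $k$ coordinates. Thus $H$ projects onto $S_y$ for all but at most $k$ values of $y$. For these $y$, the group $H \cap S_y$ is normal in $S_y$, and it suffices to show that it is almost always non-trivial. If the $S_y$ are infinite, this follows from Theorem~\ref{thm:simple}(a).

Suppose they are finite. Replace $H$ by the kernel of its projection to the exceptional coordinates, and increase $k$. Now every projection is trivial or surjective, and almost all are surjective. Call two surjective coordinates \defn{linked} if the projections have the same kernel. There cannot be $k+1$ disjoint linked pairs, as one sees from an element of $M$ that is trivial at exactly one member of each pair. Each coordinate is linked to only finitely many others, since supports are finite. So almost every $y$ is linked to no other coordinate. For such $y$, take $h \in H$ of minimal support with $h_y \ne 1$. Suppose $y' \ne y$ is in the support. The kernel of the projection to $S_{y'}$ maps onto $S_y$, so a commutator of $h$ with an element of this kernel contradicts minimality. Thus $h \in S_y$.
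\end{proof}

\begin{lemma} \label{lem:core}
Let $G$ be tame and measured, let $L_1 \subset L_2$ be closed normal subgroups of an open subgroup $U$, and let $K_i$ be the intersection of the $G$-conjugates of $L_i$. Suppose one of the following holds.
\begin{enumerate}[(a)]
\item $L_2/L_1$ is abelian of finite exponent.
\item There is a quotient $\rho \colon U \to Q$ with $L_1=L_2 \cap \ker\rho$, and $Q$ has a non-abelian simple smooth normal subgroup $S$, with trivial centralizer, whose closure contains $\rho(L_2)$.
\end{enumerate}
Then $K_2/K_1$ is a layer of $G/K_1$.
\end{lemma}

\begin{proof}
We may assume that $K_1=1$ and that $N=K_2$ is non-trivial. In case (a), $N$ embeds in a power of $L_2/L_1$. Consider case (b). A non-trivial subgroup of $Q$ that is normalized by $S$ contains $S$. A non-trivial normal subgroup of $G$ inside $N$ is not killed by $\rho$, so its image contains $S$. By Proposition~\ref{prop:socle}, $N$ therefore contains a simple sum $M=\bigoplus_{y \in Y} S_y$, and $\rho(M)$ contains $S$.

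Some $\rho(S_y)$ is non-trivial. It is simple and normalized by $S$, so it equals $S$, and the other factors are killed by $\rho$. It follows that $U$ fixes $y$, and so $N$ acts trivially on $Y$. Moreover, $Q=U/Z_U(S_y)$ is an open subgroup of $G_y/Z_G(S_y)$, and so $N$ acts on $S_y$ through $\ol{S}_y$. We obtain a continuous homomorphism $N \to \prod \ol{S}_y$. Its kernel is normal in $G$ and killed by $\rho$, so it is trivial. By Theorem~\ref{thm:simple}(a) and Lemma~\ref{lem:sum}, the inclusion $M \to N$ is continuous for the topology of $\prod \Sigma_y$, and so extends to this product. Hence $N \to \prod \ol{S}_y$ is also surjective.
\end{proof}

\subsection{Linear actions}

Call a group \defn{almost semi-simple} if it has a simple sum with trivial centralizer that consists of finitely many infinite factors.

\begin{lemma} \label{lem:linear}
Let $G$ be tame and measured, and let $A$ be an infinite faithful irreducible $\bF_\ell[G]$-module that is a finitary $G$-set. Then $G/\Phi$ is almost semi-simple for some finite normal subgroup $\Phi$.
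\end{lemma}

\begin{proof}
\textit{Step 1: Clifford theory.} Let $N$ be a normal subgroup, and let $j$ be the number of $G$-orbits on $A^2$. The relations ``$b$ is a sum of at most $i$ elements of $Na$'' form a chain of $G$-stable subsets of $A^2$, which increases strictly until it stabilizes. So every element of $\bF_\ell[N]a$ is a sum of at most $j$ elements of $Na$. Taking $a$ in a single summand, we deduce:
\begin{itemize}
\item[$(\ast)$] If $N$ permutes a family of independent subspaces of $A$, then its orbits on the family have size at most $j$.
\end{itemize}
By Proposition~\ref{prop:tame}(c), $A$ has a minimal non-zero cyclic $N$-submodule $W$, which is simple. Thus $A$ is a semi-simple $N$-module. By $(\ast)$ for $G$, it has at most $j$ isotypic components. If $W$ is finite, then $N$ is finite. In particular, a normal subgroup with finite orbits on $A$ is finite.

Suppose $W$ is infinite, and fix $w \ne 0$ in $W$. Given $e,e' \in \End_N(W)$, an element of $G$ that fixes $w$, $ew$ and $e'w$ commutes with $e$ and $e'$. It thus fixes $rw$ for every $r$ in the ring they generate. So these rings have bounded size, and the division ring $\End_N(W)$ is a finite field. By the density theorem, $W^n$ is cyclic for all $n$. The cyclic submodules of $A$ have bounded length, as $A$ is finitary. We conclude that if $N$ is infinite, then $A$ has finite length over $N$, and $Z_G(N)$ is finite. In particular, abelian normal subgroups are finite.

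\textit{Step 2: the group $\Phi$.} Let $\Phi$ be the union of the finite normal subgroups. It has the same orbits on $A$ as one of them, and so is finite. We show that $G/\Phi$ has no non-trivial abelian normal subgroup. Otherwise, let $B$ be the centralizer of $\Phi$ in the preimage of such a subgroup. Then $B$ is an infinite normal subgroup, its center $Z$ is finite, and $[B,B] \subset Z$. Thus $B$ has finite exponent $m$.

Let $T$ be a finite abelian subgroup of $B$ containing $Z$. It is normal in $B$. It acts on a simple $T$-submodule $W$ of $A$ through a cyclic quotient of order at most $m$. By $(\ast)$, a subgroup of index at most $jm$ in $B$ acts trivially on this quotient. Choose one such $W$ in each $Z$-isotypic component. An element of $Z$ acting trivially on all of them is trivial, and so $Z_B(T)$ has index at most $(jm)^j$. Choose $T$ to make this index maximal. For $b \in Z_B(T)$, the group $\langle T,b \rangle$ has the same centralizer as $T$, and so $Z_B(T)$ is abelian. Since the conjugacy classes of $B$ are finite, it follows that $Z$ has finite index in $B$, a contradiction.

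\textit{Step 3: the simple sum.} By Proposition~\ref{prop:socle}, $G/\Phi$ contains a simple sum $M/\Phi=\bigoplus_{y \in Y} S_y$, and $M$ is infinite. If the $S_y$ were finite, then $M$ would have finite orbits by Lemma~\ref{lem:sum}. So they are infinite. The preimage of $S_y$ then has a smallest subgroup $P_y$ of finite index, which is normal in $M$. Let $a_1,\ldots,a_n$ generate $A$ over $M$. If $Y$ were infinite, then by Lemma~\ref{lem:sum} some $P_y$ would fix all the $a_i$, and so act trivially. Thus $Y$ is finite.

Let $P$ be the smallest subgroup of finite index in $M$. It is perfect and centralizes $\Phi$. If $C/\Phi$ is the centralizer of $M/\Phi$, then $[[C,P],P]=1$, and so $[C,P]=1$ by the three subgroup lemma. By Step~1, $C$ is finite, and so $C=\Phi$.
\end{proof}

\subsection{Proof of the theorem}

Since $G$ is oligomorphic, it has an open subgroup whose conjugates intersect trivially. This subgroup has finitely many overgroups, so we can join it to $G$ by a maximal chain. Let $U' \subset U$ be consecutive terms, and let $L$ be the kernel of the primitive action of $U$ on $X=U/U'$. The $G$-conjugates of $L$ and of $U'$ have the same intersection. It therefore suffices to join $L$ to $U$ by finitely many steps to which Lemma~\ref{lem:core} applies.

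The group $U/L$ is tame and measured. We claim that $U$ has closed normal subgroups $L \subset A \subset B$ such that $A/L$ is elementary abelian, $B/A$ is finite, and $U/B$ is trivial or almost semi-simple. This is clear if $X$ is finite, so suppose it is infinite.

If $U/L$ has a non-trivial abelian normal subgroup $A/L$, then this subgroup is regular on $X$, self-centralizing (hence closed), and minimal normal. It is torsion by Lemma~\ref{lem:torsion}, and so elementary abelian. It is a faithful irreducible module for $U/A$, isomorphic to $X$ as a $U'$-set, and the claim follows from Lemma~\ref{lem:linear}.

Otherwise $U/L$ contains a simple sum $M$, which is transitive on $X$. A factor of $M$ that fixes a point acts trivially, so by Lemma~\ref{lem:sum} there are finitely many factors. They are infinite, since $X$ is. By Theorem~\ref{thm:simple}(a), $M$ is not regular on $X$. Its centralizer is therefore intransitive, and so trivial. This proves the claim.

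Let $S_1,\ldots,S_r$ be the simple factors in $U/B$. Let $U^0$ be the subgroup of $U$ that normalizes each $S_i$ and acts on it through $\ol{S}_i$. By Theorem~\ref{thm:simple}(b), it is an open normal subgroup of finite index. We pass from $U^0$ to $B$ by intersecting with the centralizers of the $S_i$ one at a time, and each step is as in Lemma~\ref{lem:core}(b). The step from $A$ to $L$ is as in (a). Finally, we refine $U/U^0$ and $B/A$ by composition series. Each composition factor falls under (a) or (b), for the open subgroup that normalizes its two terms. \qed

\section{Smooth approximation} \label{s:approx}

\subsection{Test families}

\begin{definition}
A \defn{test family} for $G$ consists of elements $g=g_{n,p}$ with $g^p=1$, defined for all $n \ge 1$ and all primes $p$ above a fixed bound. We require the following for every transitive $G$-set $X$, whenever $p$ is large in terms of $X$.
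\begin{enumerate}[(i)]
\item The size of $X^g$ is bounded in terms of $X$ and $n$.
\item The group $Z_G(g)$ has at most one orbit on $X^g$.
\item The set $X^g$ is non-empty if $n$ is large in terms of $X$.
\end{enumerate}
\end{definition}

\begin{proposition} \label{prop:test}
A group with a test family is smoothly approximable.
\end{proposition}

\begin{proof}
Since $G$ has a countable basis of open subgroups, it suffices to find a homogeneous subgroup with a fixed point on a given transitive $G$-set $\Omega$. Fix $n$ large. The fixed sets of the $g_{n,p}$ on $\Omega$ are non-empty and of bounded size, and there are finitely many $G$-orbits of such sets. After conjugating, we may assume that the fixed set is the same set $\Delta$ for infinitely many $p$. Put $U=G_{(\Delta)}$.

Let $X$ be transitive, and take one of these $g=g_{n,p}$ with $p$ large in terms of $X$. Then $g \in U$, and so $X^U \subset X^g$. The group $Z_G(g)$ preserves $\Delta$, so it normalizes $U$, and it has at most one orbit on $X^g$. Thus $U$ is homogeneous.
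\end{proof}

\subsection{Lifting}

\begin{proposition} \label{prop:lift}
Let $N$ be a layer of a measured group $G$. If $G/N$ has a test family, then so does $G$.
\end{proposition}

\begin{proof}
Let $\ol{g}=\ol{g}_{n,p}$ belong to the test family of $G/N$, with $p$ large. We construct a lift $g$ with $g^p=1$ that has the following properties.
\begin{itemize}
\item[(A)] The map $Z_G(g) \to Z_{G/N}(\ol{g})$ is surjective.
\item[(B)] Let $O$ be a $g$-stable $N$-orbit in a transitive $G$-set $X$. Then (i), (ii) and (iii) hold for $O^g$ and $Z_N(g)$, with bounds that do not depend on $O$.
\end{itemize}
The $g$-stable $N$-orbits are the points of $(X/N)^{\ol{g}}$, so this will prove the proposition.

\textit{Case 1: $N$ is abelian or a power of a finite group.} Then $N$ is locally finite of finite exponent, and we take $p$ prime to the exponent. Every lift of $\ol{g}$ has a power that is a lift of order dividing $p$. Let $g$ be such a lift. Two such lifts generate a finite group, and by Sylow's theorem they are conjugate by an element of $N$ in this group. This gives (A).

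For $x \in O$, the group $G_x$ contains a lift of $\ol{g}$, and hence an $N$-conjugate of $g$. Thus $O^g$ is non-empty. If $x$ and $ax$ are in $O^g$, with $a \in N$, then $g$ and $a^{-1}ga$ are conjugate under $N_x$. Hence we can take $a \in Z_N(g)$. Finally, fix $x \in O^g$ and consider the map
\[
O^g \to (X^2/N)^{\ol{g}}, \qquad x' \mapsto (x,x').
\]
The target has bounded size, and each fiber lies in an $N_x$-orbit on $O$. These orbits are points if $N$ is abelian. Otherwise $N$ is compact, and $O$ is finite of a size that depends only on $X$. This proves (B).

\textit{Case 2: $N=\prod_{y \in Y}\ol{S}_y$ with $S_y$ infinite.} By Theorem~\ref{thm:simple}(c), we can choose the classes of test elements $\sigma_{n,p}$ in the $\ol{S}_y$ so that $G$ permutes them. Call a lift $g$ of $\ol{g}$ \defn{standard} if $g^p=1$ and, for each fixed point $y$ of $\ol{g}$, it acts on $\ol{S}_y$ as conjugation by a test element $\sigma_y$.

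Standard lifts exist. Start with any lift $g$, and modify it by an element of $N$, treating each orbit of $\ol{g}$ on $Y$ separately. On an orbit of size $p$, a change in one coordinate makes that coordinate of $g^p$ trivial. The others are then trivial too, since $g$ commutes with $g^p$. At a fixed point $y$, the element $g$ acts by an inner automorphism, provided $p$ exceeds the index in Theorem~\ref{thm:simple}(b). We can make it act as a test element. The $y$ coordinate of $g^p$ is then central, and so trivial.

Any two standard lifts $g$ and $ag$ are conjugate under $N$. Again we solve $tgt^{-1}=ag$ one orbit at a time. On an orbit of size $p$, put one coordinate of $t$ equal to~1 and solve for the others in turn. The last equation follows from $(ag)^p=1$. At a fixed point, use that the test elements are conjugate and $\ol{S}_y$ has trivial center. A lift of an element of $Z_{G/N}(\ol{g})$ permutes the standard lifts, and so (A) holds for a standard lift $g$.

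Now let $O$ be as in (B). The set $Y_0$ of $y$ for which $\ol{S}_y$ acts non-trivially on $O$ is finite and $g$-stable, and $N$ acts through $N'=\prod_{y \in Y_0}\ol{S}_y$. The group $\Aut_{N'}(O)$ is finite. Take $p$ larger than its order and than $\#Y_0$. Then $g$ fixes $Y_0$ pointwise, and acts on $N'$ as conjugation by $\sigma=(\sigma_y)_{y \in Y_0}$. The element $\sigma^{-1}g$ commutes with $N'$ and has order dividing $p$, so it acts trivially on $O$. Thus $O^g=O^\sigma$ and $Z_{N'}(g)=Z_{N'}(\sigma)$, and Lemma~\ref{lem:fixed} applies. All the $N$-orbits on $X$ are conjugate under $G$, so the bounds do not depend on $O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grp}]
Suppose $G$ is tame. Starting from the trivial group, Theorem~\ref{thm:layers} and Proposition~\ref{prop:lift} produce a test family for $G$. Now apply Proposition~\ref{prop:test}.
\end{proof}

\section{Applications} \label{s:app}

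\subsection{Characters}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
The c-smooth elements are dense in every quotient of $G$, so $G$ is tame. If $G$ is measured, it is smoothly approximable by Theorem~\ref{thm:grp}. Conversely, a smooth approximation gives a counting measure with values in an ultrapower of $\bQ$ \cite[\S 5.3, \S 5.4]{classical}. It is positive on transitive sets, and so regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Let $N$ be the closure of the group of c-smooth elements. Suppose $N \ne G$, and let $X$ be a transitive $G/N$-set with more than one point. The Schwartz space $\cC(X)$ has a non-trivial simple summand. The c-smooth elements act trivially on it, so its character is a multiple of the trivial character. This is a contradiction. Thus $N=G$, and Corollary~\ref{cor:dense} applies.
\end{proof}

\subsection{Simple categories}

We use the following result from \cite[\S 1]{discrete}. Suppose a semi-simple pre-Tannakian category is generated by an \'etale algebra. Then it is the Karoubi envelope $\uRep(G,\mu)$ of $\uPerm(G,\mu)$, for some pro-oligomorphic group $G$ and regular measure $\mu$. Moreover, $X \mapsto \cC(X)$ is an anti-equivalence from finitary $G$-sets to \'etale algebras.

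\begin{proof}[Proof of Theorem~\ref{thm:cat}]
Let $(A,\phi)$ be a finite symmetry with $\phi \ne 1$. We may assume that $A$ is not a product of two non-zero algebras.

First suppose that $A$ is the unit object. The objects on which $\phi$ is trivial form a proper tensor subcategory, so they are sums of copies of the unit. They include $L \otimes L^\vee$ for every simple object $L$, and so $L$ is invertible. The simple objects thus form a group, which must have prime order. Hence $\cT$ is $\Rep(\bZ/p)$ or the category of super vector spaces.

Otherwise $A$ generates $\cT$, so $\cT=\uRep(G,\mu)$ and $A=\cC(X)$ with $X$ transitive. For each finitary $G$-set $Y$, the map $\phi$ is an automorphism of the $A$-algebra $\cC(X \times Y)$. It is therefore a family of permutations $\gamma_x$ of $Y$, depending equivariantly on $x \in X$ and naturally on $Y$. By naturality, the permutation $\gamma_x$ of $X$ preserves every $G$-orbit on every $X^n$. It is non-trivial, since $A$ generates $\cT$.

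Regard $X$ as a structure whose relations are these orbits. Replace it by a countable elementarily equivalent structure, and replace $G$ by the automorphism group of that structure. This does not change the $G$-sets generated by $X$, so we still have $\cT=\uRep(G,\mu)$. The family $\gamma_x$ is given by a ternary relation, and so it survives. Now $\gamma_x$ lies in $G$ and commutes with $G_x$. Thus $G$ has a non-trivial c-smooth element.

If $N$ were a non-trivial proper closed normal subgroup, then the $G/N$-sets would generate a non-trivial proper tensor subcategory. So $G$ is topologically simple, and hence tame. If $G$ is finite we are in case (b). Suppose it is infinite. Then it is not abelian, by Lemma~\ref{lem:lf}, and so has no non-trivial abelian normal subgroup. By Proposition~\ref{prop:socle} it contains a simple sum, which is dense. The sum acts trivially on its set of factors, so there is just one factor $S$. It is infinite and has trivial centralizer. Theorem~\ref{thm:simple} now gives $G=\ol{S}$.

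For the models (i) and (ii) we are in case (c). For the model (iii), $\cT$ is also generated by the Schwartz space on $V=u^\perp/\bF u$. We may therefore replace $G$ by the closure of its image in $\Sym(V)$, which is the symplectic group.
\end{proof}

\begin{remark} \label{rmk:list}
Let $Z$ be the center of $I(V)$. A regular measure for $I(V)/Z$ in characteristic~0 extends to $I(V)$: for $X$ transitive put $\mu(X)=m \cdot \mu(X/Z)$, where $m$ is the size of a $Z$-orbit on $X$. The measures for the symmetric group are listed in \cite{repst}. Those for $I(V)$ are listed in \cite{classical}, except in orthogonal and unitary type with $\ell=2$. This gives the description of the categories stated after Theorem~\ref{thm:cat}.
\end{remark}

\subsection{A counterexample} \label{ss:example}

Let $V$ be a classical space of symplectic type over $\bF_\ell$. Since its dual is uncountable, there is a linear functional $\lambda$ that is not of the form $\langle -,z \rangle$. Let $G$ be the stabilizer of $\lambda$ in $I(V)$.

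\begin{proposition}
The group $G$ is oligomorphic and its c-smooth elements are dense, but it is not smoothly approximable.
\end{proposition}

\begin{proof}
Let $K=\ker\lambda$. By the choice of $\lambda$ we have $K^\perp=0$. Thus $K$ is a classical space, and $S(K)$ is a normal subgroup of $G$. An element supported on a finite non-degenerate subspace $E$ commutes with $G_{(E)}$, so $S(K)$ is smooth.

Let $\psi \colon A \to B$ be an isometry of finite subspaces of $V$ that preserves $\lambda$. Choose a finite non-degenerate $E \subset K$, and $e \in E^\perp$ with $\lambda(e)=1$, such that $A+B \subset E \oplus \bF_\ell e$. Since $K^\perp=0$, we can take $E$ so large that $(A+B) \cap E^\perp=0$. Projection to $E$ then embeds $A$ and $B$ isometrically. By Witt's theorem, some element of $I(E)$ agrees with $\psi$ on these projections. It fixes $e$, and so extends $\psi$. It follows that $G$ is oligomorphic and that $S(K)$ is dense.

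The functional $\langle -,e \rangle$ on $K$ is definable. If it were equal to $\langle -,z \rangle$ with $z \in K$, then $e-z$ would be a non-zero element of $K^\perp$. By Lemma~\ref{lem:dual}, applied to $K$, the group $G$ is not measured. It is therefore not smoothly approximable, by Corollary~\ref{cor:dense}.
\end{proof}

\end{document}
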